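\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb,stmaryrd}
\usepackage[margin=2.8cm]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{convention}[theorem]{Convention}

\newcommand{\CC}{\mathbb C}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\FF}{\mathbb F}
\newcommand{\PP}{\mathbb P}
\newcommand{\cO}{\mathcal O}
\newcommand{\cC}{\mathcal C}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cH}{\mathcal H}
\newcommand{\Trop}{\mathcal T}
\newcommand{\pui}[1]{\{\!\{#1\}\!\}}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\CH}{CH}

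\begin{document}

\title{Solving equations in $p$-adic Puiseux series}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the field of Puiseux series over a non-archimedean local field is quasi-algebraically closed. In particular, for every prime $p$, every form of degree $d$ over $\QQ_p$ in more than $d$ variables has a non-trivial zero in $\QQ_p(p^{1/N})$ for some $N$. Moreover, we prove that the points of a $p$-adic tropical variety which lift to Puiseux series are the rational points of a finite union of relatively open polyhedra. Both results come from a criterion which traces Puiseux solutions to Galois fixed points over the residue field. It also yields Puiseux points on all geometrically rational varieties.
\end{abstract}

\maketitle

\section{Introduction}

A point of a tropical variety records the leading exponents of a solution of a polynomial system. Over $\CC(\!(t)\!)$ this solution may be taken to be a Puiseux series, and it can be computed by the algorithm of Jensen, Markwig and Markwig \cite{JMM}. Markwig and Ren \cite{MR} compute tropical varieties over $\QQ_p$ by treating $p$ as a variable, through the presentation $\ZZ_p=\ZZ\llbracket t\rrbracket/\langle p-t\rangle$. Admitting fractional powers of $t$ in their presentation leads to the field of $p$-adic Puiseux series
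\[ \QQ_p\pui{p}:=\bigcup_{N\geq 1}\QQ_p(p^{1/N}). \]
This field is far from algebraically closed. Its residue field is $\FF_p$, and it has many wildly ramified extensions. So one has to ask which tropical points lift to Puiseux series, and when there is a Puiseux solution at all.

The second question has a long history. By Chevalley's theorem, finite fields are \emph{quasi-algebraically closed}, or $C_1$: a form of degree $d$ in more than $d$ variables has a non-trivial zero. Lang \cite{Lang} proved the same for the maximal unramified extension of $\QQ_p$. Artin conjectured that more than $d^2$ variables suffice over $\QQ_p$ itself. This holds if $p$ is large compared to $d$ \cite{AxKochen}, but it fails in general \cite{Terjanian}, and no polynomial in $d$ suffices \cite{ArkKar}. For ramified extensions, the closest earlier results are due to Kartas. He showed that a maximal totally ramified extension of $\QQ_p$ is $C_1$ \cite{Kartas1}. Such a field has no wildly ramified extensions left. Using \cite{JK}, he also showed that for every $d$ there is a finite totally ramified extension $E/\QQ_p$, obtained by compactness, such that Artin's bound holds in degree $d$ over $E(\pi^{1/p^\infty})$, where $\pi$ is a uniformizer \cite{Kartas2}. Further transfer results for tame fields are in \cite{GK}. As far as we know, no polynomial bound was known for $\QQ_p\pui p$.

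In this article, we prove that Chevalley's bound holds over $\QQ_p\pui{p}$ and over $\FF_q\pui{t}$, for all primes and all degrees. This bound is optimal.

In Section~\ref{sec:lifting} we attach to a variety a single projective scheme $Z$ over $\overline\FF_p$. We show that the Puiseux points are Zariski dense if and only if the Galois group fixes a point of $Z$. In Section~\ref{sec:tropical} we answer the first question with an analogue of the Bieri--Groves theorem \cite{BG}. In Section~\ref{sec:cohomology} we give a geometric condition under which $Z$ has the mod $p$ cohomology of a point. In Section~\ref{sec:existence} we deduce that $O(d\log d)$ variables suffice, and composition of forms then removes the logarithm, see Theorem~\ref{thm:main} and Corollary~\ref{cor:local}. Neither resolution of singularities in mixed characteristic nor semistable reduction in higher dimension is assumed.

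\section{Tracing Puiseux solutions to the residue field}\label{sec:lifting}

In this section we lift Galois fixed points from the residue field. We do this first for curves, by an averaging argument in the style of Tate \cite{Tate}. Compare also Temkin's treatment of curves over deeply ramified fields in \cite{Temkin}. A theorem of de Jong then reduces arbitrary varieties to curves.

\begin{convention}
Fix an algebraic closure $\Omega$ of $\QQ_p$, with valuation $\nu$ normalized by $\nu(p)=1$, ring of integers $\cO$ and residue field $k=\overline\FF_p$. For a field $\QQ_p\subseteq L\subseteq\Omega$ we write $\cO_L$ for its ring of integers and $G_L:=\Gal(\Omega/L)$. If $G_L$ acts on a set $S$ and $f:S\to\Omega$ is a function, then ${}^\sigma\!f:=\sigma\circ f\circ\sigma^{-1}$.

A \emph{nodal curve} is a flat projective morphism whose geometric fibres are connected curves with at most ordinary double points. A \emph{modification} is a projective birational morphism of integral schemes.
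\end{convention}

\begin{definition}[Puiseux fields]
We call $\QQ_p\subseteq F\subseteq\Omega$ a \emph{Puiseux field} if $\nu(F^\ast)=\QQ$ and the differents over $\QQ_p$ of its finite subextensions have unbounded valuation.
\end{definition}

\begin{example}[Puiseux series]\label{ex:puiseux}
Let $K/\QQ_p$ be finite with uniformizer $\pi$. Choose compatible roots of $\pi$ and put $K\pui{\pi}:=\bigcup_N K(\pi^{1/N})$. The extension $K(\pi^{1/N})/K$ is totally ramified with different $N\pi^{(N-1)/N}$. Hence $K\pui\pi$ is a Puiseux field with the same residue field as $K$.
\end{example}

From now on, $F$ is a Puiseux field. We use three standard properties.
\begin{enumerate}
\item[(F1)] The inertia subgroup of $G_F$ is a pro-$p$ group, since $\nu(F^\ast)$ is divisible.
\item[(F2)] Every profinite extension of $G_F$ by a finite group splits. Indeed, $[F:\QQ_p]$ is divisible by every integer, so $G_F$ has cohomological dimension at most one \cite[I.5.9, II.3.3, II.5.6]{Serre}.
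\item[(F3)] $F$ is deeply ramified \cite[\S2]{CG}. Thus for every finite Galois extension $F'/F$ and every $\varepsilon>0$ there is a Galois extension $L'/L$ of finite extensions of $\QQ_p$, with $L\subseteq F$, $L'F=F'$ and the same Galois group, whose different has valuation less than $\varepsilon$.
\end{enumerate}

\begin{lemma}\label{lem:independence}
Let $F'/F$ be finite Galois with group $\Gamma$, let $\varepsilon>0$, and let $u_\sigma\in\cO$ for $\sigma\in\Gamma$, with $u_1=1$. Then there is an $\alpha\in\cO_{F'}$ with $\nu\big(\sum_\sigma u_\sigma\sigma(\alpha)\big)<\varepsilon$.
\end{lemma}
\begin{proof}
Take $L'/L$ as in (F3) and write $\cO_{L'}=\cO_L[\beta]$. Put $g:=\prod_{\sigma\neq1}(T-\sigma\beta)=\sum_jc_jT^j$, so that $g(\beta)$ generates the different. Then
\[ \sum_j c_j\sum_\sigma u_\sigma\sigma(\beta^j)=\sum_\sigma u_\sigma g(\sigma\beta)=g(\beta). \]
As the $c_j$ are integral, some $\alpha=\beta^j$ has the required property.
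\end{proof}

Let $r\in\QQ$, and let $s$ be a bijection from a set $S$ onto the circle $\{c\in\Omega\mid\nu(c)=r\}$. We call a function on $S$ \emph{small} if it is a Laurent series $\sum_jc_js^j$ over a finite extension of $\QQ_p$ such that the numbers $\nu(c_j)+jr$ are positive and tend to infinity with $|j|$.

\begin{lemma}[fixed points on a circle]\label{lem:circle}
Let $G_F$ act on $S$. Suppose that $s$ is fixed by an open subgroup, and that for all $\sigma$ we have ${}^\sigma\!s=u_\sigma s(1+\eta_\sigma)$ with $u_\sigma\in\cO^\ast$ and $\eta_\sigma$ small. Then $S$ contains infinitely many fixed points.
\end{lemma}
\begin{proof}
Choose $F'/F$ finite Galois with group $\Gamma$ such that $G_{F'}$ fixes $s$. We may index $u_\sigma$ and $\eta_\sigma$ by $\Gamma$, with $u_1=1$. Let $\varepsilon>0$ be a lower bound for the valuations on $S$ of all terms of all $\eta_\sigma$. Take $\alpha$ from Lemma~\ref{lem:independence} and put $\lambda:=\sum u_\sigma\sigma(\alpha)$. The function
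\[ f:=\sum_{\sigma\in\Gamma}{}^\sigma(\alpha s)=\lambda s(1+\eta),\qquad \eta=\lambda^{-1}\sum_{\sigma\in\Gamma}\sigma(\alpha)u_\sigma\eta_\sigma, \]
is invariant, and $\eta$ is small. By Hensel's lemma, every $c\in\Omega$ of valuation $r+\nu(\lambda)$ has exactly one preimage under $f$. If $c\in F$, this preimage is fixed. There are infinitely many such $c$, because $\nu(F^\ast)=\QQ$.
\end{proof}

\begin{proposition}[lifting on curves]\label{prop:curve}
Let $\cC=\cC_0\otimes_{\cO_L}\cO$, where $L/\QQ_p$ is finite and $\cC_0$ is a nodal curve over $\cO_L$ with smooth generic fibre. Let $G_F$ act semilinearly on $\cC$, such that an open subgroup acts through the second factor. Let $y\in\cC(k)$ be fixed, and consider the fixed points in $\cC(\cO)$ which reduce to $y$.
\begin{enumerate}
\item If $y$ is smooth with local coordinate $s$, there are infinitely many with $\nu(s)=r$ for every sufficiently small rational $r>0$. If the point $s=0$ is fixed, this holds for every rational $r>0$.
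\item If $y$ is a node $ss'=a$ and $G_F$ preserves both branches, there are infinitely many with $\nu(s)=r$ for every rational $0<r<\nu(a)$.
\item If $y$ is a node $ss'=a$ and some element exchanges the branches, there are infinitely many, and all satisfy $2\nu(s)=\nu(a)$.
\end{enumerate}
\end{proposition}
\begin{proof}
Local coordinates are taken over a finite extension of $L$, so they have finitely many conjugates. We enlarge $L$ so that all of these are defined over it.

(1) We have ${}^\sigma\!s=c_\sigma+u_\sigma s+\ldots\in\cO_L\llbracket s\rrbracket$ with $\nu(c_\sigma)>0$ and $u_\sigma$ a unit. If $0<r<\min_\sigma\nu(c_\sigma)$, the circle $\nu(s)=r$ is stable and Lemma~\ref{lem:circle} applies. If the point $s=0$ is fixed, all $c_\sigma$ vanish.

(2) The completed local ring $\cO_L\llbracket s,s'\rrbracket/\langle ss'-a\rangle$ is normal. The product of ${}^\sigma\!s$ and ${}^\sigma\!s'$ is $\sigma(a)$, and each of them vanishes on exactly one branch of the special fibre. So ${}^\sigma\!s$ has the same divisor as $s$ or as $s'$, and is a unit multiple of it. A unit is a constant times an element of $1+\langle s,s'\rangle$. If the branches are preserved, Lemma~\ref{lem:circle} therefore applies to each circle $0<r<\nu(a)$.

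(3) For some $\sigma$, the function ${}^\sigma\!s$ is a unit multiple of $s'$. Thus fixed points lie on the circle $\nu(s)=\nu(s')$. There the coordinate $z:=s/\sqrt a$ satisfies ${}^\sigma\!z=u_\sigma z^{\pm1}(1+\eta_\sigma)$ with $u_\sigma\in\cO^\ast$ and $\eta_\sigma$ small. Reducing $z$ gives a semilinear action of $G_F$ on $\PP^1_k$.

This action has a fixed point. By (F1), inertia acts through a finite $p$-subgroup of $\mathrm{PGL}_2(k)$. If that subgroup is non-trivial, it has a unique fixed point, which is then fixed by $G_F$. Otherwise the action defines a conic over an algebraic extension of $\FF_p$, and this conic has a point.

The fixed point is neither $0$ nor $\infty$, as these are exchanged. Lift it to $\xi\in\cO^\ast$. The disc $\nu(z-\xi)>0$ is stable, and the conjugates of its coordinate $z-\xi$ have the form used in (1). The argument of (1) finishes the proof.
\end{proof}

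\begin{theorem}[{de Jong, \cite[Theorem 5.9]{deJong}}]\label{thm:deJong}
Let $K/\QQ_p$ be finite. Let $\mathcal X$ be an integral projective $\cO_K$-scheme whose generic fibre $X$ is geometrically integral of dimension $m\geq1$, and let $D\subsetneq\mathcal X$ be closed. Then there are a finite Galois extension $K'/K$, a tower of nodal curves
\[ Y=Y_m\longrightarrow\ldots\longrightarrow Y_1\longrightarrow Y_0=\Spec\cO_{K'} \]
with an action of a finite group $G$, and a $G$-invariant $\cO_K$-morphism $\phi:Y\to\mathcal X$ with the following properties.
\begin{enumerate}
\item Each $Y_i\to Y_{i-1}$ has a finite $G$-stable set of disjoint marked sections through its smooth locus.
\item Let $D_0$ be the closed point, and let $D_i$ be the union of the marked sections and the preimage of $D_{i-1}$. Then $Y_i$ is smooth over $Y_{i-1}\setminus D_{i-1}$, and $\phi^{-1}D\subseteq D_m$.
\item $\phi$ is dominant, and $K(Y)/K(X)$ is Galois with group $G$.
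\end{enumerate}
\end{theorem}

\begin{convention}\label{con:model}
Fix such data with $K\subseteq F$. The map $G\to\Gal(K'/K)$ is surjective. Let $H$ be its kernel and put
\[ \cQ:=Y/H,\qquad Z:=\cQ\otimes_{\cO_{K'}}k . \]
Quotients of this kind were used by Berkovich \cite{Berkovich}. The function field of $\cQ$ is $K'(X)$, and $G_K$ acts semilinearly on $Z$.

Points of $Y_i$ are taken over $\cO_{K'}$. The profinite group $\mathcal G:=G\times_{\Gal(K'/K)}G_K$ is an extension of $G_K$ by $H$. It acts on $Y_i(\cO)$ and $Y_i(k)$, and both $\phi:Y(\cO)\to X(\Omega)$ and $Y(k)/H=Z(k)$ are equivariant. A point of $Y_i(\cO)$ is \emph{interior} if it is not contained in $D_i$. A \emph{twist} is a continuous homomorphism $\rho:G_F\to\mathcal G$ lifting the inclusion $G_F\subseteq G_K$. Finally, $X^\circ\subseteq X$ denotes a dense open subset such that the fibres of $\phi$ over $X^\circ(\Omega)$ are $H$-orbits of interior points.
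\end{convention}

\begin{lemma}\label{lem:twist}
If $G_F$ fixes the $H$-orbit of a point of $Y(k)$ or $Y(\cO)$, then some twist fixes this point. In particular, every point of $X^\circ(F)$ is the image of an interior point fixed by a twist. Conversely, $\phi$ maps every point fixed by a twist into $X(F)$.
\end{lemma}
\begin{proof}
The stabilizer of the point in the preimage of $G_F$ in $\mathcal G$ is an extension of $G_F$ by a subgroup of $H$. It splits by (F2). The other claims follow from the equivariance of $\phi$.
\end{proof}

\begin{theorem}[lifting criterion]\label{thm:lifting}
The set $X(F)$ is Zariski dense in $X$ if and only if $G_F$ fixes a point of $Z(k)$.
\end{theorem}
\begin{proof}
If $X^\circ(F)\neq\emptyset$, Lemma~\ref{lem:twist} gives a point of $Y(\cO)$ fixed by a twist. Its reduction maps to a fixed point of $Z(k)$.

Conversely, a fixed point of $Z(k)$ gives a point $y\in Y(k)$ fixed by a twist $\rho$. Let $y_i\in Y_i(k)$ be its images, and let $A_i\subseteq Y_i(\cO)$ be the set of interior points which are fixed by $\rho$ and reduce to $y_i$. The set $A_0$ is a point. The fibre of $Y_i$ over a point of $A_{i-1}$ is a curve as in Proposition~\ref{prop:curve}, so it contains infinitely many points of $A_i$. By induction, $A_i$ is Zariski dense in $Y_i\otimes\Omega$. Hence $\phi(A_m)\subseteq X(F)$ is dense.
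\end{proof}

\section{Tropical varieties over Puiseux fields}\label{sec:tropical}

Proposition~\ref{prop:curve} also specifies the valuations of the lifted points. In this section we use this to describe the part of a tropical variety which lifts to $F$. The results are not needed in the later sections.

\begin{definition}[tropical variety over $F$]
For an ideal $I\unlhd F[x_1,\ldots,x_n]$ we put
\[ \Trop_F(I):=\{-(\nu(c_1),\ldots,\nu(c_n))\mid c\in V(I)\cap(F^\ast)^n\}. \]
With the sign convention of \cite{MR}, this is a subset of the tropical variety $\Trop_\nu(I)$. The fundamental theorem \cite[Theorem 3.2.3]{MS} says that $\Trop_\Omega(I)=\Trop_\nu(I)\cap\QQ^n$.
\end{definition}

\begin{example}\label{ex:open}
We adapt the classical example of Chevalley and Abhyankar \cite{Abhyankar}. Let $F=\QQ_p\pui p$ and $I=\langle x^p-x-p^{-1}-y\rangle$. Over $\Omega$ there are solutions with $\nu(x)=-1/p$ and $\nu(y)=r$ for all rational $r>-1$. Put $b_l:=\sum_{j=1}^lp^{-1/p^j}$, so that $b_l^p-b_l\equiv p^{-1}-p^{-1/p^l}$ modulo $\cO$.

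If $r<0$, then $x=b_l+p^{r/p}$ gives $\nu(y)=r$ for large $l$. If $r\geq0$, any solution has $\nu(x-b_l)=-1/p^{l+1}$ for all $l$. This is impossible for $x\in\QQ_p(p^{1/N})$ and $p^{l+1}\nmid N$. So $\Trop_F(I)$ ends in the middle of a ray of $\Trop_\nu(I)$, and it does not contain the end point.
\end{example}

\begin{lemma}[monomial charts]\label{lem:charts}
Let $g_1,\ldots,g_n$ be units on $Y\setminus D_m$. Every point of $Y(k)$ has a tower of \'etale neighbourhoods $V_i\to Y_i$ in which each index $i\geq 1$ is of one of three types:
\begin{description}
\item[plain] $V_i$ is smooth over $V_{i-1}$ and meets no marked section;
\item[marked] $V_i$ is \'etale over $V_{i-1}\times\mathbb A^1$ with coordinate $s_i$, and $s_i=0$ is the only marked section it meets;
\item[nodal] $V_i$ is \'etale over $\{s_is_i'=a_i\}\subseteq V_{i-1}\times\mathbb A^2$ and meets no marked section.
\end{description}
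Moreover, let $J$ be the set of marked and nodal indices. Then each $g_l$ and each $a_i$ is a unit times a Laurent monomial in a uniformizer of $K'$ and the $s_j$, $j\in J$. For $a_i$, only indices $j<i$ occur.
\end{lemma}
\begin{proof}
The three types are the local structure of nodal curves. We show inductively that $Y_i$ is log regular with boundary $D_i$, and that the group of its monomials is generated by the uniformizer and the $s_j$ with $j\in J$, $j\leq i$. On a log regular scheme, a function which is invertible off the boundary is locally a unit times a Laurent monomial, and it lies in the log structure if it is regular \cite[Theorem 11.6]{Kato}. This applies to $a_i$ on $V_{i-1}$. So in all three cases $V_i\to V_{i-1}$ is log smooth, and $V_i$ is log regular by \cite[Theorem 8.2]{Kato}. At the top of the tower, the same statement applies to the $g_l$.
\end{proof}

\begin{theorem}[structure theorem]\label{thm:polyhedral}
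For every ideal $I\unlhd F[x_1,\ldots,x_n]$, the set $\Trop_F(I)$ is the set of rational points of a finite union of relatively open rational polyhedra.
\end{theorem}
\begin{proof}
We use induction on the dimension of the subvariety $U$ of the torus defined by $I$. The case of dimension zero is clear. We may assume that $U$ is integral. We may also assume that it is geometrically integral, since otherwise $U(F)$ lies in the singular locus. Define $U$ over a finite extension $K\subseteq F$ of $\QQ_p$. Apply Theorem~\ref{thm:deJong} to its closure $\mathcal X\subseteq\PP^n_{\cO_K}$ and to $D=\mathcal X\setminus U$.

The points outside $X^\circ$ are covered by induction. By Lemma~\ref{lem:twist} it remains to describe the valuations of $\phi(P)$, where $P$ runs through the interior points fixed by some twist.

Cover $Y(k)$ by finitely many charts from Lemma~\ref{lem:charts}, with $g_l=x_l\circ\phi$. Consider one chart, a $k$-point $y$ of it and a twist $\rho$ fixing the image of $y$. An interior point $P$ which reduces to $y$ lifts uniquely to the chart. Put $r:=(\nu(s_j(P)))_{j\in J}$. Then $\nu(\phi(P))=\ell(r)$ and $\nu(a_j(P))=\ell_j(r)$ for rational affine maps $\ell,\ell_j$ which depend only on the chart. The map $\ell_j$ involves only the $r_i$ with $i<j$.

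Now build the points fixed by $\rho$ one curve at a time, as in the proof of Theorem~\ref{thm:lifting}. By Proposition~\ref{prop:curve}, every step is possible. The values of $r_j$ which occur are exactly the rational numbers satisfying the appropriate one of the following conditions:
\[
\begin{array}{ll}
r_j=0 & \text{if $s_j(y)\neq0$},\\
r_j>0 & \text{if $j$ is marked and $s_j(y)=0$},\\
r_j=\ell_j(r) & \text{if $j$ is nodal and $s_j(y)=0\neq s_j'(y)$},\\
0<r_j<\ell_j(r) & \text{at a node whose branches $\rho$ preserves},\\
2r_j=\ell_j(r) & \text{at a node whose branches $\rho$ exchanges}.
\end{array}
\]
The case depends only on $y$ and $\rho$. So $r$ runs through the rational points of a relatively open rational polyhedron, and hence so does $\ell(r)$. Although there are infinitely many pairs $(y,\rho)$, each chart gives at most $5^m$ different polyhedra.
\end{proof}

\section{Cohomology of the special fibre}\label{sec:cohomology}

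To find a fixed point on $Z$, we will show that $Z$ is acyclic modulo $p$. The argument is a decomposition of the diagonal in the spirit of Bloch and Srinivas \cite{BS} and Esnault \cite{Esnault}. Since wild inertia is a $p$-group, we need coefficients in $\FF_p$, and so we cannot divide by the order of $H$.

\begin{convention}
Only the action of $H$ on the tower matters in this section. We may thus replace $K'$ by a finite extension, which changes neither $H$ nor $Z$. Schemes and group actions are over $\cO_{K'}$, and for a projective scheme $W$ we write
\[ H^i(W):=H^i_{\text{\'et}}(W\otimes_{\cO_{K'}} k,\FF_p), \]
omitting the base change if $W$ is given over $k$. We call $W$ \emph{acyclic} if $H^0(W)=\FF_p$ and all other groups vanish. A morphism is \emph{acyclic} if all its fibres over $k$-points are. By proper base change it then induces isomorphisms on all $H^i$. Acyclic morphisms are stable under base change and composition.
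\end{convention}

The first lemma is the \'etale version of classical results of Smith and Floyd, see \cite[Chapter III]{Bredon}.

\begin{lemma}\label{lem:smith}
Let a finite group $\Gamma$ act on an acyclic projective $k$-scheme $W$. Then $W/\Gamma$ is acyclic. If $\Gamma$ is a $p$-group, the fixed locus $W^\Gamma$ is acyclic. Moreover, if $A\to B$ is a $\Gamma$-equivariant acyclic morphism of projective $\cO_{K'}$-schemes, then $A/\Gamma\to B/\Gamma$ is acyclic.
\end{lemma}
\begin{proof}
Let $|\Gamma|=p$. The action on $U:=W\setminus W^\Gamma$ is free, so the equivariant cohomology $H^i_\Gamma(W,W^\Gamma)=H^i_c(U/\Gamma)$ vanishes for large $i$. For large $i$ we get
\[ \FF_p=H^i_\Gamma(W)=H^i_\Gamma(W^\Gamma)=\textstyle\bigoplus_jH^j(W^\Gamma). \]
Thus $W^\Gamma$ is non-empty and acyclic. Then $H^\ast(W,W^\Gamma)=0$, hence $H^\ast_c(U/\Gamma)=0$, and $H^\ast(W/\Gamma)=H^\ast(W^\Gamma)$. Both claims follow for $p$-groups by induction along a central series.

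In general, let $P$ be a Sylow $p$-subgroup and $q:W\to W/\Gamma$ the quotient map. Summing over cosets shows that $\FF_p=(q_\ast\FF_p)^\Gamma$ is a direct summand of $(q_\ast\FF_p)^P$. The cohomology of the latter is that of $W/P$, so $W/\Gamma$ is acyclic.

Finally, the fibre of $A/\Gamma$ over the image of $b\in B(k)$ is universally homeomorphic to the quotient of the fibre $A_b$ by the stabilizer of $b$.
\end{proof}

\begin{definition}[cohomology of a function field]
Let $E/K'$ be a finitely generated field extension. A \emph{model} of $E$ is an integral projective $\cO_{K'}$-scheme with function field $E$. We put
\[ \cH^i(E):=\varinjlim_{S\text{ model of }E}H^i(S). \]
An $E$-point $x$ of a projective $\cO_{K'}$-scheme $W$ extends to some model, and so defines a map $x^\ast:H^i(W)\to\cH^i(E)$.
\end{definition}

\begin{lemma}[refining nodal curves]\label{lem:refine}
Let a finite group $\Gamma$ act on a nodal curve $\cC\to S$ with smooth generic fibre, where $S$ is a model of $E$. Let $\cC'\to\cC$ be a modification. Then there is an equivariant modification $T\to S$ with the following property. For every equivariant modification $T'\to T$ there is an acyclic equivariant modification $\cC''\to\cC\times_ST'$ whose map to $\cC$ factors through $\cC'$.
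\end{lemma}
\begin{proof}
Replacing $\cC'$ by the main component of the fibre product of its translates, we may assume that it is equivariant. It has the same generic fibre as $\cC$.

We use flattening \cite[5.2.2]{RG} and Temkin's stable modification theorem \cite[Theorems 1.1, 1.2, 1.5]{Temkin}. Over a suitable normal alteration $S_1\to S$, the strict transform of $\cC'$ is flat and has a stable modification $\cC_1$. This is a nodal curve over $S_1$ with the same generic fibre, and it is unique up to unique isomorphism. These properties persist over larger alterations. So we may assume that $S_1$ is projective, that its function field $E_1$ is Galois over $E^\Gamma$, and that $\Gal(E_1/E^\Gamma)$ acts on it. By uniqueness, the group
\[ \Gamma_1:=\Gamma\times_{\Gal(E/E^\Gamma)}\Gal(E_1/E^\Gamma) \]
acts on $\cC_1\to S_1$. It is an extension of $\Gamma$ by $\Delta:=\Gal(E_1/E)$.

The map $\cC_1\to\cC\times_SS_1$ is acyclic. To see this over a closed point of $S_1$, pull back to a discrete valuation ring dominating its local ring. We obtain a modification of normal surfaces whose target has only singularities of type $A$. These are rational, so the fibres are geometrically connected with $H^1(\cO)=0$. They are acyclic by the Artin--Schreier sequence.

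Put $T:=S_1/\Delta$. By Lemma~\ref{lem:smith}, the map $\cC_1/\Delta\to\cC\times_ST$ is acyclic. The $\Delta$-invariant map $\cC_1\to\cC'$ factors through $\cC_1/\Delta$. Let $\cC''$ be the reduction of $(\cC_1/\Delta)\times_TT'$.

It remains to see that the generic fibre $\cC_E$ is dense in $\cC''$. The group $\Delta$ is transitive on the fibres of $S_2:=S_1\times_TT'\to T'$, so every component of $S_2$ dominates $T'$. By flatness the same holds for $\cC_1\times_{S_1}S_2$, whose underlying space maps onto $\cC''$.
\end{proof}

\begin{proposition}\label{prop:injective}
Let $\eta\in\cQ(K'(X))$ be the generic point. Then $\eta^\ast:H^i(Z)\to\cH^i(K'(X))$ is injective.
\end{proposition}
\begin{proof}
Every modification of $Y_j$ is dominated by an acyclic $H$-equivariant one. This is trivial for $j=0$. For $j>0$, apply Lemma~\ref{lem:refine} to $Y_j\to Y_{j-1}$, and use the induction hypothesis to choose $T'$ acyclic over $Y_{j-1}$.

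Now let $S\to\cQ$ be a modification. Choose an acyclic equivariant modification $Y''\to Y$ on which $Y\dashrightarrow S$ becomes a morphism. The composition $Y''/H\to S\to\cQ$ is acyclic by Lemma~\ref{lem:smith}. Hence $H^i(Z)=H^i(\cQ)\to H^i(S)$ is injective.
\end{proof}

\begin{proposition}[rational equivalence]\label{prop:cycles}
Let $x,x'\in\cQ(E)$. If the class of $x-x'$ in $\CH_0(\cQ_E)$ is killed by an integer $N$ prime to $p$, then $x^\ast=x'^\ast$.
\end{proposition}
\begin{proof}
First let $h:\PP^1_E\to W$ be a morphism to a projective $\cO_{K'}$-scheme. Apply Lemma~\ref{lem:refine} to $\PP^1_S$ and the closure of the graph of $h$, where $S$ is a model of $E$. Then $h$ extends to $\cC''\to W$, and $\cC''\to T$ is acyclic. So every class on $\cC''$ comes from $T$, and therefore $h(0)^\ast=h(\infty)^\ast$.

Next let $\alpha\in H^i(Z)$. Consider the incidence scheme $U_b\subseteq Z\times\Sym^bZ$ with its finite projection $u$ to $\Sym^bZ$, and the quotient map $q:Z^b\to\Sym^bZ$. Adding the pullbacks along the $b$ natural maps $Z^b\to U_b$ defines a trace
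\[ u_\ast\FF_p\longrightarrow(q_\ast\FF_p)^{\mathfrak S_b}=\FF_p. \]
On the stalk at a cycle $\sum m_jz_j$ it is $(c_j)\mapsto\sum m_jc_j$. Let $\alpha_b\in H^i(\Sym^bZ)$ be the trace of the pullback of $\alpha$ to $U_b$. Then $\alpha_1=\alpha$. The description on stalks shows that addition of cycles pulls $\alpha_{b+c}$ back to $\mathrm{pr}_1^\ast\alpha_b+\mathrm{pr}_2^\ast\alpha_c$. We regard $\alpha_b$ as a class in $H^i(\Sym^b\cQ)$, since the special fibre of $\Sym^b\cQ$ is universally homeomorphic to $\Sym^bZ$.

By \cite[Example 1.6.3]{Fulton} there are an effective zero-cycle $\gamma$ and a morphism $h:\PP^1_E\to\Sym^b\cQ$ with $h(0)=Nx+\gamma$ and $h(\infty)=Nx'+\gamma$. The first paragraph gives
\[ Nx^\ast\alpha+\gamma^\ast\alpha_{b-N}=Nx'^\ast\alpha+\gamma^\ast\alpha_{b-N}, \]
and $N$ is invertible in $\FF_p$.
\end{proof}

The next result allows us to enlarge $E$ before looking for a rational equivalence. It uses an Euler characteristic in place of a degree, an idea familiar from \cite{ELW}.

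\begin{proposition}[descent]\label{prop:descent}
Let $V$ be an integral smooth projective $E$-scheme such that $\chi(V,\cO_V)$ is prime to $p$. Then $\cH^i(E)\to\cH^i(E(V))$ is injective.
\end{proposition}
\begin{proof}
Let $\beta\in H^i(S)$ vanish in $H^i(\mathcal V)$, where $\mathcal V\to S$ is a morphism of models of $E(V)$ and $E$. After blowing up $\mathcal V$, its fibre over $E$ is smooth, as $E$ has characteristic zero. This fibre is birational to $V$, so its structure sheaf has the same Euler characteristic $\chi$. By flattening we may further assume that $\mathcal V\to S$ is flat.

Let $g:\mathcal V_k\to S_k$ be the map of geometric special fibres. The complex $A:=Rg_\ast\cO_{\mathcal V_k}$ is perfect of rank $\chi$. The unit, the multiplication and the trace give maps
\[ \cO_{S_k}\longrightarrow A\longrightarrow R\mathcal{H}om(A,A)\longrightarrow\cO_{S_k}, \]
whose composition is multiplication by $\chi$. Hence $g^\ast$ is injective on $H^i(S_k,\cO_{S_k})$.

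Frobenius minus the identity is surjective on the finite-dimensional $k$-spaces $H^j(S_k,\cO_{S_k})$. So the Artin--Schreier sequence embeds $H^i(S)$ functorially into $H^i(S_k,\cO_{S_k})$, and $\beta=0$.
\end{proof}

\begin{definition}[$p$-connected varieties]\label{def:pconnected}
Let $X$ be smooth, projective and geometrically connected. Put $E:=\Omega(X)$ and let $\eta\in X(E)$ be the generic point. We call $X$ \emph{$p$-connected} if there are a point $x_0\in X(\Omega)$ and an integral smooth projective $E$-scheme $V$ such that
\begin{enumerate}
\item $\chi(V,\cO_V)$ is prime to $p$,
\item $\eta-x_0$ has finite order prime to $p$ in $\CH_0(X_{E(V)})$.
\end{enumerate}
\end{definition}

\begin{example}\label{ex:rational}
If $X_\Omega$ is rational or stably rational, then $\eta-x_0$ vanishes in $\CH_0(X_E)$, and we may take $V=\Spec E$. If $X$ is rationally connected, then $\eta-x_0$ has finite order \cite{BS}, called the torsion order of $X_\Omega$. So $X$ is $p$-connected whenever $p$ does not divide this number.
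\end{example}

\begin{theorem}\label{thm:acyclic}
If $X$ is $p$-connected, then $Z$ is acyclic.
\end{theorem}
\begin{proof}
Choose a resolution $\widetilde X\to\cQ_{K'}$. It maps birationally onto $X_{K'}$, so we may lift $x_0$ to it. After enlarging $K'$, this lift, the scheme $V$ and the relation in Definition~\ref{def:pconnected} are all defined with $K'$ in place of $\Omega$. We now write $E=K'(X)$.

The group $\CH_0$ is a birational invariant of smooth projective varieties over any field \cite[Example 16.1.11]{Fulton}. So the relation holds on $\widetilde X_{E(V)}$, and hence on $\cQ_{E(V)}$. By Propositions~\ref{prop:cycles} and~\ref{prop:descent}, the maps $\eta^\ast,x_0^\ast:H^i(Z)\to\cH^i(E)$ agree. The first is injective by Proposition~\ref{prop:injective}, and the second factors through the cohomology of a point. As $Z$ is non-empty, it is acyclic.
\end{proof}

\section{Existence of Puiseux solutions}\label{sec:existence}

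We now combine the lifting criterion with Theorem~\ref{thm:acyclic}, and then apply the result to hypersurfaces.

\begin{theorem}\label{thm:points}
Let $X$ be a $p$-connected variety over a Puiseux field $F$. Then $X(F)$ is Zariski dense.
\end{theorem}
\begin{proof}
We may assume $\dim X\geq1$. Define $X$ over a finite extension $K\subseteq F$ of $\QQ_p$, and construct $Z$ from any projective model. By (F1), the inertia subgroup of $G_F$ acts $k$-linearly on $Z$ through a finite $p$-group. Its reduced fixed locus $W$ is acyclic by Theorem~\ref{thm:acyclic} and Lemma~\ref{lem:smith}.

The remaining action of $G_F$ on $W$ is a descent datum to the residue field $k_F$ of $F$. The descended scheme comes from a projective scheme $W_0$ over a finite field $\FF_q\subseteq k_F$. The trace formula modulo $p$ \cite[Th\'eor\`eme 2.2]{Deligne} gives
\[ \#W_0(\FF_q)\equiv\sum_i(-1)^i\operatorname{tr}\big(\mathrm{Frob}\mid H^i(W)\big)=1\pmod p . \]
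So $G_F$ fixes a point of $Z(k)$, and Theorem~\ref{thm:lifting} applies.
\end{proof}

\begin{corollary}\label{cor:rational}
Let $K/\QQ_p$ be finite with uniformizer $\pi$, and let $X$ be a smooth projective variety over $K$. Suppose that $X$ is geometrically stably rational, or rationally connected with torsion order prime to $p$. Then $X(K(\pi^{1/N}))\neq\emptyset$ for some $N$.
\end{corollary}
\begin{proof}
Combine Theorem~\ref{thm:points} with Examples~\ref{ex:puiseux} and~\ref{ex:rational}.
\end{proof}

The torsion order of a hypersurface may well be divisible by $p$. This is where the auxiliary scheme $V$ is needed. We find it among the pairs of lines joining two points.

\begin{proposition}\label{prop:hypersurface}
A smooth hypersurface $X\subseteq\PP^{n-1}$ of degree $d$ is $p$-connected if
\[ n>2d(1+\log_pd). \]
\end{proposition}
\begin{proof}
As $n\geq3$, the hypersurface is geometrically connected. Let $f$ be its equation, let $x_0\in X(\Omega)$, and represent $\eta$ and $x_0$ by vectors over $E=\Omega(X)$. Expand
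\[ f(\eta+uz)=\sum_{j=1}^du^jf_j(z),\qquad f(x_0+uz)=\sum_{j=1}^du^jg_j(z). \]
The forms $f_j,g_j\in E[z_1,\ldots,z_n]$ have degree $j$. Let $M\subseteq\PP_E^{n-1}$ be the scheme they define. The homology modules of their Koszul complex give coherent sheaves on $M$. The alternating sum of the Hilbert series of these modules is
\[ h(T)=(1-T)^{-n}\prod_{j=1}^d(1-T^j)^2 . \]
Modulo $p$, the factor $1-T^j$ vanishes at $T=1$ to order exactly $p^{\nu(j)}$. Moreover,
\[ 2\sum_{j=1}^dp^{\nu(j)}\leq2\sum_{p^l\leq d}p^l\lfloor d/p^l\rfloor\leq2d(1+\log_pd)<n . \]
So $h$ has a pole at $T=1$ modulo $p$, and infinitely many of its coefficients are prime to $p$. In large degrees, Hilbert functions are Euler characteristics. Hence some coherent sheaf on $M$ has Euler characteristic prime to $p$.

The Grothendieck group of coherent sheaves is generated by the structure sheaves of integral closed subschemes. Choose such a subscheme $V_0\subseteq M$ of least dimension with $p\nmid\chi(\cO_{V_0})$. Then every sheaf on $V_0$ with smaller support has Euler characteristic divisible by $p$. A resolution $V\to V_0$ therefore satisfies $\chi(\cO_V)\equiv\chi(\cO_{V_0})\not\equiv0$ modulo $p$.

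The generic point of $V_0$ is a point $z\in X(E(V))$, because $f_d=f$. By the definition of $M$, it either equals $\eta$ or is joined to $\eta$ by a line in $X$. The same holds for $x_0$. So $\eta=z=x_0$ in $\CH_0(X_{E(V)})$.
\end{proof}

To pass to singular forms we use the following approximation theorem.

\begin{theorem}[{Moret-Bailly, \cite{MB}}]\label{thm:MB}
Let $R$ be a henselian valuation ring of rank one whose fraction field has separable completion, and let $0\neq t\in R$ be a non-unit. If a finitely presented $R$-scheme has a point in $R/t^eR$ for all $e$, then it has a point in $R$.
\end{theorem}

\begin{theorem}\label{thm:main}
Every Puiseux field $F$ is quasi-algebraically closed.
\end{theorem}
\begin{proof}
First let $g$ be any form of degree $d$ in $n>2d(1+\log_pd)$ variables, scaled to have coefficients in $\cO_F$. For every $e$ there is a form congruent to $g$ modulo $p^e$ which defines a smooth hypersurface. By Proposition~\ref{prop:hypersurface} and Theorem~\ref{thm:points}, this hypersurface has a point in $\PP^{n-1}(F)=\PP^{n-1}(\cO_F)$. So the projective scheme $g=0$ has a point in $\cO_F/p^e$ for all $e$. By Theorem~\ref{thm:MB}, $g$ has a non-trivial zero.

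Now suppose that a form $f$ of degree $d$ in $n>d$ variables has no non-trivial zero. We use the substitution of Artin and Lang \cite{Lang}. Put $f^{(1)}:=f$ and
\[ f^{(l+1)}:=f\big(f^{(l)}(\mathbf x_1),\ldots,f^{(l)}(\mathbf x_n)\big), \]
with disjoint sets of variables $\mathbf x_1,\ldots,\mathbf x_n$. Then $f^{(l)}$ is a form of degree $d^l$ in $n^l$ variables without non-trivial zeros. For large $l$ we have
\[ n^l>2d^l(1+l\log_pd), \]
which contradicts the first paragraph.
\end{proof}

Reducing the presentation $\ZZ_p=\ZZ\llbracket t\rrbracket/\langle p-t\rangle$ and its fractional versions modulo $p$ carries the result over to positive characteristic.

\begin{corollary}[Chevalley's theorem for Puiseux series]\label{cor:local}
Let $K$ be a non-archimedean local field of any characteristic, with uniformizer $\pi$. Forms of degrees $d_1,\ldots,d_r$ over $K$ in more than $d_1+\ldots+d_r$ variables have a common non-trivial zero in $K(\pi^{1/N})$ for some $N$. In particular, $K\pui\pi$ is quasi-algebraically closed. The bound on the number of variables is optimal for all $d_1,\ldots,d_r$.
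\end{corollary}
\begin{proof}
We first show that $K\pui\pi$ is $C_1$. In characteristic zero this is Theorem~\ref{thm:main}. Otherwise $K=\FF_q(\!(t)\!)$ with $t=\pi$. Let $R$ be the valuation ring of the perfect henselian field $K\pui t$. Let $F:=K_0\pui p$, where $K_0/\QQ_p$ is unramified with residue field $\FF_q$. For every $e$ there is an isomorphism
\[ R/t^eR\xrightarrow{\ \sim\ }\cO_F/p\cO_F,\qquad t^{1/N}\longmapsto p^{1/eN}. \]
Take a form over $R$ of degree $d$ in $n>d$ variables, reduce it modulo $t^e$ and lift it to $\cO_F$. The lift has a zero in $\PP^{n-1}(\cO_F)$, so the form has one in $\PP^{n-1}(R/t^eR)$. Theorem~\ref{thm:MB} gives a zero over $R$.

In both cases $K\pui\pi$ has finite residue field. So it has an unramified extension of every degree $d$, whose norm is a form of degree $d$ in $d$ variables without non-trivial zeros. Over a $C_1$ field with such forms in all degrees, the statement for systems holds by \cite[Theorem 4]{Lang}. Norm forms in disjoint sets of variables show that the bound is optimal.
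\end{proof}

\begin{remark}
We have not bounded the denominator $N$. We also do not know whether the condition on the torsion order can be dropped from Corollary~\ref{cor:rational}. Finally, our proof uses roots of $\pi$ of order prime to $p$, through (F1) and (F2). So it does not decide the question in \cite{Kartas2} whether Artin's bound $d^2$ holds over the smaller field $\QQ_p(p^{1/p^\infty})$.
\end{remark}

\end{document}
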